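\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\mathop{}\!\mathrm{d}}
\newcommand{\Rp}{\sR_n^{\eps,\delta}}
\DeclareMathOperator{\E}{\mathbf{E}}
\let\Pr\relax
\DeclareMathOperator{\Pr}{\mathbf{P}}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\Var}{Var}
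\DeclareMathOperator{\dv}{div}

\title{Every learnable class of distributions is privately learnable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every class of distributions that can be learned to arbitrary accuracy in total variation distance can also be learned to arbitrary accuracy under $(\eps,\delta)$-differential privacy. This proves a conjecture of Ashtiani for the usual notion of learnability. If the Yatracos class has VC-dimension $D$, then the private minimax rate from $n$ samples is at most $\sqrt{D/n}+D\log(n/\delta)/(\eps n)$, up to a constant factor in the first term and logarithmic factors in the second. Both terms are needed. We also determine, up to logarithmic factors in the privacy term, the private minimax rates of normal and Ising models on any given graph.
\end{abstract}

\tableofcontents

\section{Introduction}

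Differential privacy~\cite{DMNS} requires that the law of a published statistic change very little when one observation is replaced. It protects the individuals in a data set, but it makes some statistical tasks impossible. Threshold functions on the real line have VC-dimension one, and yet they cannot be privately learned from any finite number of examples~\cite{ALMM}. Nor can one privately estimate an arbitrary distribution function in the supremum norm~\cite{BNSV}.

In this work we consider \emph{density estimation}, or \emph{distribution learning}, in total variation distance. Suppose that the members of a class can be learned to any desired accuracy from a number of samples depending only on that accuracy. Can the same be done privately, and at what cost? Ashtiani conjectured that learnable classes are privately learnable (see~\cite{BKMS}). Bun, Kamath, Mouzakis, and Singhal~\cite{BKMS} gave what they call a weak refutation: a class that can be learned to one fixed accuracy, but not privately to that accuracy. The question for classes that are learnable to every accuracy has, to our knowledge, remained open. We prove that the answer is yes, with no assumption on the class.

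For the cost, we start from the approach of Devroye, Mehrabian, and Reddad~\cite{DMR} to normal and Ising graphical models. Following Yatracos, they compare two densities through the empirical frequency of the set on which one exceeds the other. These sets have small VC-dimension, so the resulting rate does not depend on the size of the parameters. We use a further feature of such comparisons: each of them moves by only $O(1/n)$ when an observation is replaced. This lets us build a stable estimate of the region under the unknown density, from which many random points can be published. It follows that the same VC-dimension controls the private rate.

\subsection{Main results}

Let $\sR_n(\sF)$ be the minimax expected total variation error for learning a class $\sF$ from $n$ samples, and let $\Rp(\sF)$ be the same quantity for $(\eps,\delta)$-private estimators. Section~\ref{sec:prelim} has the definitions. Throughout, $n\ge16$ and $\eps,\delta\in(0,1]$, and we put
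\begin{equation}\label{eq:parameters}
L=\log(n/\delta),\qquad
k=\left\lceil \frac{768\,L\log(16L)}{\eps}\right\rceil,\qquad
N=\left\lfloor\frac{n}{2k}\right\rfloor .
\end{equation}
Thus $k$ is of order $\eps^{-1}L\log L$. Our estimators use $k$ batches of $N$ observations.

\begin{thm}[Main result for arbitrary classes]\label{thm:general}
Let $\sF$ be any class of probability measures on a standard Borel space. If $N\ge1$, then for every integer $r\ge1$,
\[
\Rp(\sF)\le \sR_r(\sF)+96\,r\,\sR_N(\sF)+1/n .
\]
\end{thm}

Letting first $n$ and then $r$ tend to infinity answers the qualitative question.

\begin{cor}\label{cor:equivalence}
Fix $\eps\in(0,1]$, and let $\delta\in(0,1]$ either be fixed or depend on $n$ with $\delta\ge e^{-\sqrt n}$. Then $\Rp(\sF)\to0$ if and only if $\sR_n(\sF)\to0$.
\end{cor}

Theorem~\ref{thm:general} uses the non-private estimator at two different accuracies, and the number of samples can grow a great deal. For robust estimators the overhead is only of order $k$. Let $d_H$ denote the Hamming distance between samples. Call a deterministic estimator $\hat f$ on $N$ observations \emph{$(\alpha,K)$-robust} for $\sF$ if, for every $f\in\sF$ and an i.i.d.\ sample $S$ from $f$,
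\[
\E\Big\{\sup_{S'}\big[\TV(\hat f(S'),f)-K\,d_H(S,S')/N\big]\Big\}\le\alpha .
\]
In words, an adversary who sees the sample and replaces a fraction $\eta$ of it can raise the expected error to at most $\alpha+K\eta$.

\begin{thm}\label{thm:robust}
Let $N\ge1$ and $1\le K\le L$. If a class of densities $\sF$ has an $(\alpha,K)$-robust estimator on $N$ observations, then
$\Rp(\sF)\le 193K\alpha+e^{-N}$.
\end{thm}

We next turn to the classes to which the method of Yatracos applies. For these, privacy only adds a second term to the usual bound of $\sqrt{D/n}$.

\begin{thm}[Main result for finite VC-dimension]\label{thm:vc}
There are absolute constants $c_1,c_2>0$ for which the following hold.
\begin{enumerate}[label=(\roman*)]
\item Let $\sF$ be a class of densities whose Yatracos class has VC-dimension at most $D$, where $D\ge1$. There is an $(\eps,\delta)$-private estimator $\hat f$ with values in $\sF$ such that, given $n$ i.i.d.\ samples from any distribution $P$,
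\[
\E\{\TV(\hat f,P)\}\le c_1\left(\inf_{f\in\sF}\TV(f,P)+\sqrt{\frac Dn}+\frac{kD}{n}\log\Big(e+\frac{n}{kD}\Big)\right).
\]
\item For every integer $D\ge2$ there is a class $\sS_D$, whose Yatracos class has VC-dimension at most $D$, such that whenever $\delta\le n^{-2}$,
\[
\Rp(\sS_D)\ge c_2\min\left\{1,\sqrt{\frac Dn}+\frac{DL}{\eps n}\right\}.
\]
\end{enumerate}
\end{thm}

Hence, for $P\in\sF$, an error of $\alpha\le1/2$ is reached once $n$ exceeds a constant multiple of
\[
\frac{D}{\alpha^2}+\frac{DL}{\alpha\eps}\,\log(1/\alpha)\log L ,
\]
and part (ii) matches this apart from the factor $\log(1/\alpha)\log L$. By Dudley's bound (Lemma~\ref{lem:dudley}), part (i) applies with $D=p+1$ to every exponential family with $p$ parameters, with no restriction on the parameters or on the sufficient statistic. It also applies with $D=O(s(t+1))$ to densities on $\R$ made of $s$ polynomial pieces of degree $t$, since their Yatracos sets are unions of $O(s(t+1))$ intervals. The locations and lengths of the pieces play no role.

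For the classes studied in~\cite{DMR}, the bound is nearly attained on every graph.

\begin{thm}\label{thm:graph}
Let $G$ be a graph with $d$ vertices and $m$ edges, and put $p=m+d$. Let $\sF$ be either the class $\sF_G$ of normal graphical models or the class $\sI_G$ of Ising models on $G$. If $\delta\le1/n$, then for absolute constants $c_1,c_2>0$,
\[
c_1\min\left\{1,\sqrt{\frac pn}+\frac{p}{\eps n}\right\}\le\Rp(\sF)\le c_2\left(\sqrt{\frac pn}+\frac{kp}{n}\log\Big(e+\frac n{kp}\Big)\right).
\]
\end{thm}

All of these results concern the number of samples. We make no claim about running time.

After the related work and the preliminaries, Section~\ref{sec:release} develops the two tools behind the upper bounds. Theorems~\ref{thm:general} and~\ref{thm:robust} are proved in Section~\ref{sec:general}, Theorem~\ref{thm:vc} in Section~\ref{sec:vc}, and Theorem~\ref{thm:graph} in Section~\ref{sec:graph}. Section~\ref{sec:discussion} lists the questions that remain.

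\subsection{Related work}

The minimum distance estimate is due to Yatracos~\cite{Yatracos}, and its analysis through the VC-dimension is developed in~\cite{DL}. Devroye, Mehrabian, and Reddad~\cite{DMR} showed that it attains the minimax rate $\min\{1,\sqrt{(m+d)/n}\}$ for $\sF_G$ and $\sI_G$. They do not consider privacy.

The closest general result in the private setting is due to Bun, Kamath, Steinke, and Wu~\cite{BKSW}. Besides a bound on the VC-dimension, it needs a cover of the class with boundedly many elements in each small ball. Aden-Ali, Ashtiani, and Kamath~\cite{AAK} constructed such covers for normal distributions. They need not exist even when $D=2$: the laws that put mass $1-3\alpha$ at $0$ and mass $3\alpha$ at some positive integer are at distance $3\alpha$ from each other and from the point mass at $0$. Afzali, Ashtiani, and Liaw~\cite{AAL1,AAL2} overcame this obstacle for normal mixtures, using list decoding and list global stability. Hopkins, Kamath, Majid, and Narayanan~\cite{HKMN} and Asi, Ullman, and Zakynthinou~\cite{AUZ} turn robust estimators into private ones, at a cost governed by volumes or dimensions in a parameter space. Theorem~\ref{thm:robust} needs no parameter space. Ben-David, Bie, Canonne, Kamath, and Singhal~\cite{BBCKS} obtain general results, including one for Yatracos classes, when some of the data are public. Without public data, we know of no earlier finite bound in terms of $D$ alone.

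Several of our ingredients have precedents. Aggregating estimates from disjoint batches goes back to Nissim, Raskhodnikova, and Smith~\cite{NRS}. Points under the graph of a density are the basis of correlated sampling, which was used to derive privacy from stability in~\cite{GKM,Stability,KKMV}. On a countable space, those reductions could replace Proposition~\ref{prop:private} in a proof of Corollary~\ref{cor:equivalence}. Private generation of samples was studied by Raskhodnikova, Sivakumar, Smith, and Swanberg~\cite{RSSS}, and Cohen et al.~\cite{HotPATE} generate them by coordinated voting among the members of an ensemble. What we add is a way of publishing as many points as there are observations in a batch, with a number of batches that is only polylogarithmic for fixed $\eps$. It rests on the familiar fact that strong convexity makes minimizers stable~\cite{BE}.

We use the published points in the way that public examples are used in semi-private classification~\cite{BNS,ABM}. The bounded tests in Section~\ref{sec:vc} are in the spirit of the $\rho$-estimators of Baraud, Birg\'e, and Sart~\cite{BBS}, and we control them by offset symmetrization~\cite{LRS}. The lower bound in Theorem~\ref{thm:vc} is the standard group privacy argument for histograms. The one in Theorem~\ref{thm:graph} combines the small edge perturbations of~\cite{DMR} with the fingerprinting, or score attack, method~\cite{KMS,CWZ}.

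\section{Preliminaries}\label{sec:prelim}

The sample space $\sX$ is a standard Borel space. An \emph{estimator} is a possibly randomized map from $\sX^n$ to the probability measures on $\sX$; measurability is understood in the universal sense. Two samples are \emph{neighbors} if they differ in one position. A randomized map $A$ is \emph{$(\eps,\delta)$-private} if
\[
\Pr\{A(S)\in E\}\le e^\eps\Pr\{A(S')\in E\}+\delta
\]
for all neighbors $S,S'$ and all measurable sets $E$. Any further processing of the output that does not look at the sample preserves this property. By iteration, if $d_H(S,S')=w$, then
\begin{equation}\label{eq:group}
\Pr\{A(S)\in E\}\le e^{w\eps}\big(\Pr\{A(S')\in E\}+w\delta\big).
\end{equation}

We write $\TV(P,Q)=\sup_B|P(B)-Q(B)|$ and
\[
\sR_n(\sF)=\inf_{\hat P}\sup_{P\in\sF}\E\{\TV(\hat P(S),P)\},\qquad S\sim P^n .
\]
Restricting the infimum to $(\eps,\delta)$-private estimators defines $\Rp(\sF)$. Privacy is required for all inputs, whether or not they come from a member of $\sF$. The empirical measure of $S$ is $P_S$, and $P_S\phi$ is the average of $\phi$ over $S$.

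A \emph{class of densities} is a nonempty set of measurable functions $f\colon\sX\to[0,\infty)$ of integral one with respect to a fixed $\sigma$-finite measure $\mu$. We identify a density with its law. The \emph{Yatracos class} of $\sF$ is
\[
\sA=\big\{\{x\colon f(x)>g(x)\}\colon f,g\in\sF\big\}.
\]
Its main property is that $\TV(f,g)=\sup_{A\in\sA}|\int_Af-\int_Ag|$ for $f,g\in\sF$. A class of sets \emph{shatters} a finite set if every subset of it is a trace of the class, and the \emph{VC-dimension} is the largest size of a shattered set. We need the following classical facts.

\begin{thm}\label{thm:vcfacts}
Let $\sB$ be a countable class of measurable sets of VC-dimension at most $D$, where $D\ge1$. Let $Q$ be a probability measure and $S\sim Q^j$, where $j\ge1$. For an absolute constant $c$:
\begin{enumerate}[label=(\roman*)]
\item \textup{(Sauer's lemma, \cite[Chapter~4]{DL})} $\sB$ has at most $(e+e\ell/D)^D$ traces on any $\ell$ points.
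\item \textup{(Haussler~\cite{Haussler})} For $0<\xi\le1$, there is a subclass of at most $e(D+1)(2e/\xi)^D$ sets such that every $B\in\sB$ satisfies $Q(B\triangle B')\le\xi$ for some $B'$ in the subclass.
\item \textup{(\cite[Chapters~3 and~4]{DL})} $\E\sup_{B\in\sB}|P_S(B)-Q(B)|\le c\sqrt{D/j}$.
\item \textup{(Blumer et al.~\cite{BEHW})} $\E\sup\{Q(B)\colon B\in\sB,\ P_S(B)=0\}\le c\,(D/j)\log(e+j/D)$, where $\sup\emptyset=0$.
\end{enumerate}
\end{thm}

\begin{lem}[Dudley {\cite[Theorem~7.2]{Dudley}}]\label{lem:dudley}
If $V$ is a vector space of real functions, then the class of sets $\{v>0\}$, $v\in V$, has VC-dimension at most $\dim V$.
\end{lem}

Let $\nu$ be the product of $\mu$ and Lebesgue measure on $\sX\times(0,\infty)$. The \emph{subgraph} of a density $f$ is
\[
U_f=\{(x,t)\colon 0<t<f(x)\}.
\]
It has $\nu(U_f)=1$, and the first coordinate of a uniform point of $U_f$ has density $f$. With $\|\cdot\|_2$ the norm of $L^2(\nu)$,
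\begin{equation}\label{eq:subgraph}
\nu(U_f\setminus U_g)=\TV(f,g),\qquad \|\one_{U_f}-\one_{U_g}\|_2^2=2\TV(f,g).
\end{equation}

\begin{lem}\label{lem:pdim}
The VC-dimension of $\{U_f\colon f\in\sF\}$ is at most that of the Yatracos class of $\sF$.
\end{lem}
\begin{proof}
Suppose that the subgraphs shatter $(x_1,t_1),\dots,(x_\ell,t_\ell)$, and let $I\subseteq\{1,\dots,\ell\}$. Choose $f$ whose subgraph contains exactly the points indexed by $I$, and $g$ whose subgraph contains exactly the others. Then $f(x_i)>t_i\ge g(x_i)$ for $i\in I$, and $f(x_i)\le t_i<g(x_i)$ for $i\notin I$. So the $x_i$ are distinct and are shattered by the Yatracos class.
\end{proof}

A \emph{Poisson process} with integrable intensity $\lambda$ consists of a Poisson number of points, with mean $\int\lambda\dif\nu$, drawn independently from the density proportional to $\lambda$. Its restrictions to disjoint sets are independent Poisson processes (see~\cite{LP}). Let $\Pi,\Pi'$ have intensities $\lambda,\lambda'$, where $\lambda=e^\gamma\lambda'$ and $\gamma$ is bounded. Conditioning on the number of points shows that the likelihood ratio of $\Pi$ with respect to $\Pi'$, at a configuration $\zeta$, is $R(\zeta)=\exp\{\sum_{z\in\zeta}\gamma(z)-\int(\lambda-\lambda')\dif\nu\}$, and that for $a\ge1$,
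\begin{equation}\label{eq:poisson}
\log\E\{R(\Pi')^a\}=\int\big(e^{a\gamma}-1-a(e^\gamma-1)\big)\lambda'\dif\nu .
\end{equation}

Logarithms are natural. The symbols $c,c_1,c_2,\dots$ stand for positive absolute constants, whose values may change from one proof to the next.

\section{Publishing points under a density}\label{sec:release}

We represent an estimate of a subgraph by an element of
\[
\sK=\Big\{h\in L^2(\nu)\colon 0\le h\le1,\ \int h\dif\nu\le2\Big\}.
\]
This set is convex and bounded, and it is closed by Fatou's lemma. Split the first $kN$ observations into batches $S_1,\dots,S_k$ of size $N$. Each batch will produce an element of $\sK$, which we think of as a vote on every point $(x,t)$. We average the votes and publish a Poisson process whose intensity is a function of the average.

\subsection{The private point process}

Put $\Lambda=16L$, and for $s\in[0,1]$ let
\[
u(s)=\max\{1,\Lambda^{3-4s}\},\qquad
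\psi(s)=\begin{cases}0&\text{if }s\le1/4,\\ e^{1-u(s)}&\text{if }s>1/4.\end{cases}
\]
Then $0\le\psi\le1$. Also, $\psi(s)=1$ for $s\ge3/4$, and $\psi(s)\le e^{1-\Lambda}$ for $s\le1/2$. For $h\in\sK$ and $M>0$, let $\Pi_M(h)$ be a Poisson process with intensity $M\psi(h)$. Markov's inequality gives
\begin{equation}\label{eq:support}
\nu\{h>1/4\}\le8,
\end{equation}
so $\Pi_M(h)$ has at most $8M$ points in expectation.

\begin{prop}\label{prop:private}
Let $1\le M\le8n$, and let $h_1,\dots,h_k,h_1'\in\sK$ satisfy $M\|h_1-h_1'\|_2^2\le\Lambda$. Let $h$ be the average of $h_1,h_2,\dots,h_k$, and $h'$ the average of $h_1',h_2,\dots,h_k$. Then for every measurable set $E$ of configurations,
\[
\Pr\{\Pi_M(h)\in E\}\le e^\eps\Pr\{\Pi_M(h')\in E\}+\delta .
\]
\end{prop}
\begin{proof}
Let $Z=\{h>1/4,\ h'>1/4\}$, and let $\Pi,\Pi'$ be the restrictions of the two processes to $Z$. Since $|h-h'|\le1/k\le1/4$, both $h$ and $h'$ are at most $1/2$ outside $Z$. By \eqref{eq:support}, each process has a point outside $Z$ with probability at most
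\[
\delta_0=8Me^{1-\Lambda}.
\]

On $Z$, the logarithm of the ratio of the intensities is $\gamma=u(h')-u(h)$, which is bounded. Put $a=3\Lambda/\eps$ and $\kappa=4\log\Lambda$, so that $k\ge4a\kappa$ by \eqref{eq:parameters}. Write $v=u(h')$. The function $\log u$ is $\kappa$-Lipschitz and $\kappa|h-h'|\le1$, whence
\[
a|\gamma|\le av\big(e^{\kappa|h-h'|}-1\big)\le2a\kappa v|h-h'|\le\frac v2\,|h_1-h_1'|\le\frac v2 .
\]
Therefore,
\[
e^{a\gamma}-1-a(e^\gamma-1)\le e^{a\gamma}-1-a\gamma\le\frac{(a\gamma)^2}{2}e^{a|\gamma|}\le\frac{v^2e^{v/2}}8(h_1-h_1')^2 .
\]
The intensity of $\Pi'$ is $Me^{1-v}$, and $v^2e^{-v/2}\le16e^{-2}$. So by \eqref{eq:poisson}, the likelihood ratio $R$ of $\Pi$ with respect to $\Pi'$ satisfies
\[
\log\E\{R(\Pi')^a\}\le\frac2e\,M\|h_1-h_1'\|_2^2\le\Lambda .
\]
Since $(a-1)\eps\ge2\Lambda$,
\[
\Pr\{R(\Pi)>e^\eps\}=\E\big\{R(\Pi')\one_{\{R(\Pi')>e^\eps\}}\big\}\le e^{-(a-1)\eps}\E\{R(\Pi')^a\}\le e^{-\Lambda}.
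\]
It follows that $\Pr\{\Pi\in E\}\le e^\eps\Pr\{\Pi'\in E\}+e^{-\Lambda}$. Returning to the unrestricted processes adds at most $(1+e^\eps)\delta_0$ to the last term. Finally,
\[
e^{-\Lambda}+(1+e)\delta_0\le82Me^{-\Lambda}\le656\,n\,(\delta/n)^{16}\le\delta .\qedhere
\]
\end{proof}

When $h$ is close to the indicator of a subgraph, the published points resemble a sample from the corresponding density.

\begin{lem}\label{lem:sample}
Let $h\in\sK$, let $f$ be a density, and suppose that $16\|h-\one_{U_f}\|_2^2\le\xi\le1/2$. Then the number of points of $\Pi_M(h)$ is Poisson with mean at least $M/2$. Given this number, their first coordinates, listed in random order, are i.i.d.\ from a density within total variation distance $\xi$ of $f$.
\end{lem}
\begin{proof}
The functions $\psi(h)$ and $\one_{U_f}$ agree wherever $|h-\one_{U_f}|\le1/4$, and differ by at most $1$ elsewhere. By Chebyshev's inequality, $\int|\psi(h)-\one_{U_f}|\dif\nu\le\xi$. Thus $w=\int\psi(h)\dif\nu$ satisfies $|w-1|\le\xi$, and $\int|\psi(h)/w-\one_{U_f}|\dif\nu\le2\xi$. Passing to the first coordinate cannot increase the total variation distance.
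\end{proof}

\subsection{A stable minimum distance estimate}

If one observation can change a vote completely, then Proposition~\ref{prop:private} allows only about $L$ points to be published. To publish $N$ points, we want the squared change of a vote to be $O(1/N)$. The minimum distance estimate need not behave this way, because its criterion can have distant near-minimizers. The next lemma repairs this. Its hypotheses are the two properties of the Yatracos criterion $\rho(S,f)=2\sup_{A\in\sA}|P_S(A)-\int_Af|$ that matter to us.

\begin{lem}\label{lem:stable}
Let $\iota\colon\sF\to\sK$ and $\rho\colon\sX^N\times\sF\to[0,\infty)$. Suppose that for all $f,g\in\sF$, all $S$, and all neighbors $S'$ of $S$,
\begin{equation}\label{eq:criterion}
\|\iota f-\iota g\|_2^2\le\rho(S,f)+\rho(S,g),\qquad|\rho(S,f)-\rho(S',f)|\le b .
\end{equation}
Then there is a map $\Phi\colon\sX^N\to\sK$ such that, for all such $f$, $S$ and $S'$,
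\[
\|\Phi(S)-\iota f\|_2^2\le2\rho(S,f),\qquad\|\Phi(S)-\Phi(S')\|_2^2\le b .
\]
\end{lem}
\begin{proof}
For $h\in\sK$, let
\[
F_S(h)=\sup_{g\in\sF}\big\{\|h-\iota g\|_2^2-\rho(S,g)\big\}.
\]
As $\sK$ is bounded, $F_S$ is finite and Lipschitz. Moreover, $F_S(h)-\|h\|_2^2$ is a supremum of affine functions, so it is convex. Hence $F_S$ has a unique minimizer $\Phi(S)$ in the closed convex set $\sK$, and
\begin{equation}\label{eq:strong}
F_S(h)\ge F_S(\Phi(S))+\|h-\Phi(S)\|_2^2\qquad\text{for all }h\in\sK .
\end{equation}
The first hypothesis gives
\[
\|\Phi(S)-\iota f\|_2^2-\rho(S,f)\le F_S(\Phi(S))\le F_S(\iota f)\le\rho(S,f).
\]
The second gives $|F_S-F_{S'}|\le b$. Applying \eqref{eq:strong} to both $S$ and $S'$ and adding, we get
\[
2\|\Phi(S)-\Phi(S')\|_2^2\le(F_S-F_{S'})(\Phi(S'))+(F_{S'}-F_S)(\Phi(S))\le2b .\qedhere
\]
\end{proof}

In our applications the supremum defining $F_S$ can be taken over a countable set, and $F_S(h)$ is measurable in $S$. By \eqref{eq:strong}, $\Phi(S)$ is then a limit of near-minimizers chosen measurably from a countable dense subset of $\sK$, so $\Phi$ is measurable.

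We will always use the lemma with $h=k^{-1}\sum_{j=1}^k\Phi(S_j)$. Replacing an observation affects at most one batch. So Proposition~\ref{prop:private} shows that
\begin{equation}\label{eq:condition}
\Pi_M(h)\text{ is $(\eps,\delta)$-private if }1\le M\le8n\text{ and }Mb\le16L .
\end{equation}
For i.i.d.\ data, convexity of the squared norm gives, for every $f\in\sF$,
\begin{equation}\label{eq:average}
\E\|h-\iota f\|_2^2\le2\E\rho(S_1,f).
\end{equation}

\section{Learning arbitrary classes}\label{sec:general}

In both proofs of this section, we publish a synthetic sample and hand it to a non-private estimator.

\subsection{Proof of Theorem~\ref{thm:general}}

Let $\hat P_N$ and $\hat P_r$ be estimators on $N$ and $r$ observations, with worst-case expected errors $\alpha_N$ and $\alpha_r$ over $\sF$. Averaging an estimator over its internal randomness does not increase its error, so we take both to be deterministic. We will publish $r$ observations at once, as a single point of $\sX^r$.

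Let $Q_j$ be the $r$-fold product of $\hat P_N(S_j)$, for $1\le j\le k$. Take any $\sigma$-finite measure $\mu$ on $\sX^r$ with respect to which these laws have densities $q_1,\dots,q_k$, and apply Section~\ref{sec:release} to the space $(\sX^r,\mu)$. Put
\[
h=\frac1k\sum_{j=1}^k\one_{U_{q_j}},\qquad M=2\log n .
\]
We publish only the first coordinates of the points of $\Pi_M(h)$. If there is at least one, we choose one uniformly and apply $\hat P_r$ to it. Otherwise we output a fixed distribution.

The published process is Poisson with mean measure
\[
B\mapsto M\int_B\int_0^\infty\psi(h(x,t))\dif t\dif\mu(x).
\]
This measure does not depend on $\mu$. Indeed, if $\dif\mu=w\dif\mu'$, then passing to $\mu'$ multiplies every $q_j(x)$ by $w(x)$, and hence multiplies the inner integral by $w(x)$. Any two choices of $\mu$ can be compared in this way with their sum. In particular, the choice $\mu=\sum_jQ_j$, with jointly measurable densities, shows that the estimator is measurable.

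To check privacy, fix two neighboring samples and choose a $\mu$ that dominates the laws $Q_j$ for both. At most one vote changes, by at most $2$ in squared norm. Since $2M\le16L$, Proposition~\ref{prop:private} applies.

To check accuracy, let the data come from $P\in\sF$, and put
\[
\xi=\frac{32}k\sum_{j=1}^k\TV(Q_j,P^r).
\]
Total variation is subadditive over products, so $\E\xi\le32r\alpha_N$. Given the data, choose a $\mu$ for which $P^r$ also has a density $q$. By convexity and \eqref{eq:subgraph}, $16\|h-\one_{U_q}\|_2^2\le\xi$. If $\xi\le1/2$, then by Lemma~\ref{lem:sample} the process is empty with probability at most $e^{-M/2}=1/n$. If it is not empty, the chosen point has a law within $\xi$ of $P^r$. As the loss lies in $[0,1]$, the expected error is at most
\[
\Pr\{\xi>1/2\}+\frac1n+\E\xi+\alpha_r\le\alpha_r+96r\alpha_N+\frac1n .
\]
Taking the infimum over the two estimators finishes the proof. \qed

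\subsection{Proof of Theorem~\ref{thm:robust}}

Let $\hat f$ be the robust estimator. Put $\iota f=\one_{U_f}$ and
\[
\rho(S,f)=2\sup_{S'\in\sX^N}\big[\TV(\hat f(S'),f)-K\,d_H(S,S')/N\big].
\]
This function is continuous in $f$, so suprema over $\sF$ reduce to a countable $L^1$-dense subclass. Taking $S'=S$ shows that $\rho(S,f)\ge2\TV(\hat f(S),f)$. The first condition in \eqref{eq:criterion} now follows from \eqref{eq:subgraph} and the triangle inequality. The second holds with $b=2K/N$, by the triangle inequality for $d_H$.

Let $h$ be the average vote and let $M=8N$. Since $Mb=16K\le16L$, the process $\Pi_M(h)$ is private by \eqref{eq:condition}. If it has at least $N$ points, we list them in random order and apply $\hat f$ to the first coordinates of the first $N$. Otherwise we output a fixed density.

Suppose that the data come from $f\in\sF$, and let $\xi=16\|h-\one_{U_f}\|_2^2$. Robustness and \eqref{eq:average} give $\E\xi\le64\alpha$. Condition on data for which $\xi\le1/2$. By Lemma~\ref{lem:sample}, the number $J$ of points is Poisson with mean at least $4N$, so
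\[
\Pr\{J<N\}\le e^N\E\{e^{-J}\}\le e^{N-4N(1-1/e)}\le e^{-N}.
\]
Given $J\ge N$, the synthetic sample can be coupled with a sample from $f^N$ so that their expected Hamming distance is at most $\xi N$. By robustness, the conditional expected error is at most $\alpha+K\xi$. Altogether, the expected error is at most
\[
\Pr\{\xi>1/2\}+e^{-N}+\alpha+K\E\xi\le(129+64K)\alpha+e^{-N},
\]
which is at most $193K\alpha+e^{-N}$. \qed

\section{Learning classes of finite VC-dimension}\label{sec:vc}

Applying Theorem~\ref{thm:robust} to the minimum distance estimate would give an error of order $\sqrt{D/N}$. To do better, we ask less of the published points. They only have to cover most of $U_f$, and for this the error is of order
\[
\beta=\frac DN\log\Big(e+\frac ND\Big).
\]
The points then yield a finite list of candidates, and the unused half of the data selects one of them.

\subsection{Proof of the upper bound in Theorem~\ref{thm:vc}}

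The bound is trivial if $n<2kD$. So we may assume that $D$ is an integer and that $N\ge D$. Then $n/(4k)\le N\le n/(2k)$, and it suffices to prove the bound with $\beta$ as its last term. We may also assume that $\sF$ is countable: passing to a countable $L^1$-dense subclass does not increase the VC-dimension or change $\inf_f\TV(f,P)$.

We first choose $\iota$ and $\rho$. Let $\chi(s)=\min\{1,\max\{2-s,0\}\}$, and soften the subgraph by setting
\[
(\iota f)(x,t)=\chi(t/f(x)),
\]
with value $0$ when $f(x)=0$. Then $\iota f=1$ on $U_f$ and $\int\iota f\dif\nu=3/2$, so $\iota f\in\sK$. We soften the Yatracos set $\{f>g\}$ to the function $\phi_{f,g}=(f-g)/(f+g)$, where $0/0=0$, and put
\[
\rho(S,f)=12\sup_{g\in\sF}\Big\{\int\phi_{f,g}f\dif\mu-P_S\phi_{f,g}-\frac12\int\phi_{f,g}^2f\dif\mu\Big\}.
\]
Taking $g=f$ shows that $\rho\ge0$.

\begin{lem}\label{lem:soft}
These choices satisfy \eqref{eq:criterion} with $b=24/N$.
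\end{lem}
\begin{proof}
The second condition holds because $|\phi_{f,g}|\le1$. For the first, let $\Delta=\int(f-g)^2/(f+g)\dif\mu$. Use $g$ in the supremum for $\rho(S,f)$, and $f$ in the one for $\rho(S,g)$. As $\phi_{g,f}=-\phi_{f,g}$, the empirical terms cancel, and
\[
\rho(S,f)+\rho(S,g)\ge12(\Delta-\Delta/2)=6\Delta .
\]
Now let $y\ge z\ge0$ with $y>0$. The function $t\mapsto\chi(t/y)-\chi(t/z)$ is nonnegative and has integral $3(y-z)/2$. It is also at most $2(y-z)/y$. For $t\le2z$ this holds because $\chi$ is $1$-Lipschitz, and for $t>2z$ because $\chi(t/y)\le\chi(2z/y)\le2-2z/y$. Hence
\[
\int_0^\infty\big(\chi(t/y)-\chi(t/z)\big)^2\dif t\le\frac{3(y-z)^2}y\le\frac{6(y-z)^2}{y+z}.
\]
Integrating over $\sX$ gives $\|\iota f-\iota g\|_2^2\le6\Delta$.
\end{proof}

\begin{lem}\label{lem:deviation}
For every $f\in\sF$ and every distribution $P$, if $S\sim P^N$, then
\[
\E\rho(S,f)\le c\beta+24\TV(f,P).
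\]
\end{lem}
\begin{proof}
We can couple $S$ with a sample from $f^N$ at expected Hamming distance $N\TV(f,P)$. By Lemma~\ref{lem:soft}, it is thus enough to treat $P=f$.

Write $S=(X_1,\dots,X_N)$, and let $S'$ be an independent copy. Let $\phi$ range over the functions $\phi_{f,g}$, $g\in\sF$, and put $w_\phi=\phi-\phi^2/4$. By Jensen's inequality,
\begin{align*}
\frac{\E\rho(S,f)}{12}
&\le\E\sup_\phi\Big\{(P_{S'}-P_S)\phi-\frac12P_{S'}\phi^2\Big\}\\
&=\E\sup_\phi\Big\{(P_{S'}-P_S)w_\phi-\frac14(P_{S'}+P_S)\phi^2\Big\}.
\end{align*}
Exchanging the $i$th points of $S$ and $S'$ changes neither their joint law nor the last term. So, with independent uniform signs $\sigma_i$, the right-hand side is at most
\[
\frac2N\E\sup_\phi Y_\phi,\qquad\text{where}\quad Y_\phi=\sum_{i=1}^N\Big(\sigma_iw_\phi(X_i)-\frac{\phi(X_i)^2}4\Big).
\]

Condition on $S$. Almost surely $f(X_i)>0$ for all $i$. When $f(x)>0$ and $-1<s<1$, we have $s<-\phi_{f,g}(x)$ if and only if $\big(x,f(x)\frac{1+s}{1-s}\big)\in U_g$. By Lemma~\ref{lem:pdim}, the sets of such pairs $(x,s)$, as $g$ varies, have VC-dimension at most $D$. Apply Theorem~\ref{thm:vcfacts}(ii) to them, with $\xi=D/N$ and with $Q$ the product of $P_S$ and the uniform law on $(-1,1)$. We obtain a set $\sC$ of the functions $\phi$, with $\log|\sC|\le cN\beta$, such that every $\phi$ has some $\phi'\in\sC$ with $P_S|\phi-\phi'|\le2D/N$. Each summand of $Y_\phi$ is a $2$-Lipschitz function of $\phi(X_i)\in[-1,1]$, so
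\[
\sup_\phi Y_\phi\le\max_{\phi\in\sC}Y_\phi+4D .
\]
Since $w_\phi^2\le2\phi^2$, averaging over the signs gives
\[
\E\{e^{Y_\phi/4}\mid S\}\le\exp\Big\{\sum_{i=1}^N\Big(\frac{w_\phi(X_i)^2}{32}-\frac{\phi(X_i)^2}{16}\Big)\Big\}\le1 .
\]
Jensen's inequality now yields $\E\{\max_{\phi\in\sC}Y_\phi\mid S\}\le4\log|\sC|$, and the lemma follows.
\end{proof}

Let $h$ be the average vote given by Lemma~\ref{lem:stable}, and publish $\Pi=\Pi_N(h)$. This is private by \eqref{eq:condition}, since $Nb=24\le16L$. Fix an enumeration of $\sF$. For every set of the form $\Pi\cap U_g$ with $g\in\sF$, keep the first density that produces it. Call the resulting finite list $\sG$.

\begin{lem}\label{lem:list}
We have $\E\log|\sG|\le cN\beta$. If the data come from $P$, then for every $f\in\sF$,
\[
\E\min_{g\in\sG}\TV(f,g)\le c\big(\beta+\TV(f,P)\big).
\]
\end{lem}
\begin{proof}
By Lemma~\ref{lem:pdim} and Theorem~\ref{thm:vcfacts}(i), $\log|\sG|\le D\log(e+e|\Pi|/D)$. The first claim follows from $\E|\Pi|\le8N$ and Jensen's inequality.

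For the second, let $g^*\in\sG$ satisfy $\Pi\cap U_{g^*}=\Pi\cap U_f$, and let $B=U_f\cap\{h\ge3/4\}$. By \eqref{eq:subgraph},
\[
\TV(f,g^*)\le\nu(U_f\setminus B)+\nu(B\setminus U_{g^*}).
\]
Since $\iota f=1$ on $U_f$, the first term is at most $16\|h-\iota f\|_2^2$. By \eqref{eq:average} and Lemma~\ref{lem:deviation}, its expectation is at most $c(\beta+\TV(f,P))$.

For the second term, condition on the batches. The intensity of $\Pi$ on $B$ is exactly $N$. Add to $\Pi\cap B$ an independent Poisson process of intensity $N$ on $U_f\setminus B$. The result consists of $J$ independent uniform points of $U_f$, where $J$ is Poisson with mean $N$. None of them lies in $B\setminus U_{g^*}$, by the choice of $g^*$. The sets $B\setminus U_g$, $g\in\sF$, have VC-dimension at most $D$. When $J\ge N/2$, apply Theorem~\ref{thm:vcfacts}(iv) to the first $\lceil N/2\rceil$ points. By Chebyshev's inequality, $\Pr\{J<N/2\}\le4/N$. Hence
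\[
\E\nu(B\setminus U_{g^*})\le c\beta+4/N\le(c+4)\beta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vc}(i)]
Let $S_0$ consist of the $n_0=n-kN\ge n/2$ observations outside the batches. For $g\in\sF$, let
\[
s(g)=\sup_{A\in\sA}\Big|\int_Ag\dif\mu-P_{S_0}(A)\Big|.
\]
Choose $\hat f\in\sG$ with probability proportional to $\exp\{-\eps n_0s(\hat f)/2\}$. This is the exponential mechanism of McSherry and Talwar~\cite{MT}.

If an observation in $S_0$ is replaced, then the law of $\sG$ is unchanged and each $s(g)$ moves by at most $1/n_0$. So each selection probability changes by a factor of at most $e^\eps$. If an observation in a batch is replaced, then $S_0$ is unchanged, and $\hat f$ is obtained by processing the private output $\Pi$. Thus $\hat f$ is $(\eps,\delta)$-private.

Let $\pi_g$ be the probability of selecting $g$. Bounding the normalizing sum from below by its largest term gives $s(g)\le\min_{\sG}s+2\log(1/\pi_g)/(\eps n_0)$. The entropy of $(\pi_g)$ is at most $\log|\sG|$, so
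\[
\E\{s(\hat f)\mid\sG,S_0\}\le\min_{g\in\sG}s(g)+\frac{2\log|\sG|}{\eps n_0}.
\]
Fix $f\in\sF$. The main property of the Yatracos class gives $\TV(\hat f,f)\le s(\hat f)+s(f)$. Also, $s(g)\le s(f)+\TV(f,g)$ for every $g$. Therefore,
\[
\E\TV(\hat f,f)\le2\E s(f)+\E\min_{g\in\sG}\TV(f,g)+\frac{4\E\log|\sG|}{\eps n}.
\]
By Theorem~\ref{thm:vcfacts}(iii), $\E s(f)\le\TV(f,P)+c\sqrt{D/n}$. By Lemma~\ref{lem:list} and the inequality $N\le\eps n$, the other two terms are at most $c(\beta+\TV(f,P))$. Add $\TV(f,P)$ and take the infimum over $f$.
\end{proof}

\subsection{Proof of the lower bound in Theorem~\ref{thm:vc}}

Let $\sS_D$ be the class of probability mass functions on $\{0,1,2,\dots\}$ with at most $D$ atoms. Its Yatracos sets have at most $D$ elements, so their VC-dimension is at most $D$. The class contains all distributions on $D$ fixed points, whose minimax risk is well known to be of order $\min\{1,\sqrt{D/n}\}$ even without privacy (see, e.g., \cite{HJW}). It remains to obtain the second term.

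Let $s=D-1$ and
\[
q=\min\Big\{\frac1s,\frac{\log(1/\delta)}{8\eps n}\Big\}.
\]
Take $s$ disjoint blocks of $\ell$ positive integers, and independently choose $y_j$ uniformly from the $j$th block. Let $f$ have mass $q$ at each $y_j$ and the remaining mass at $0$. Draw $S$ from $f^n$, and let $\hat f$ be any private estimator.

Fix $j$, and obtain $S'$ from $S$ by changing every occurrence of $y_j$ to $0$. Then $S'$ is independent of $y_j$. A probability mass function has at most $2/q$ atoms of mass at least $q/2$, so
\[
\Pr\{\hat f(S')(y_j)\ge q/2\}\le\frac2{q\ell}.
\]
By Markov's inequality, $w=d_H(S,S')$ is at most $2nq$ with probability at least $1/2$. In that case $e^{w\eps}\le\delta^{-1/4}$. We also have $w\le n\le\delta^{-1/2}$. Applying \eqref{eq:group} conditionally on $S$ and on $y_1,\dots,y_s$, we find
\[
\Pr\{\hat f(S)(y_j)\ge q/2\}\le\frac12+\frac{2\delta^{-1/4}}{q\ell}+\delta^{1/4}.
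\]
As $\delta\le n^{-2}\le1/256$, this is at most $4/5$ when $\ell$ is large. Every $j$ for which the event fails contributes at least $q/2$ to $\TV(\hat f,f)=\sum_y\max\{f(y)-\hat f(y),0\}$. So the expected error, averaged over $f$, is at least $sq/10$. Since $s\ge D/2$ and $\log(1/\delta)\ge2L/3$, this is at least $c\min\{1,DL/(\eps n)\}$. The larger of the two lower bounds gives the claim. \qed

\section{Learning normal and Ising graphical models}\label{sec:graph}

Let $G=(\{1,\dots,d\},E)$. The class $\sF_G$ consists of the nondegenerate normal densities on $\R^d$ whose inverse covariance matrix vanishes at every off-diagonal position outside $E$. The class $\sI_G$ consists of the laws on $\{-1,1\}^d$ proportional to $e^{\langle\theta,T(x)\rangle}$, $\theta\in\R^p$, where
\[
T(x)=\big((x_ix_j)_{\{i,j\}\in E},\,(x_i)_{1\le i\le d}\big).
\]

\subsection{Proof of the upper bound in Theorem~\ref{thm:graph}}

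As observed in~\cite{DMR}, the logarithm of a ratio of two densities from either class lies in the span of $1$, the coordinates of $T$, and $x_1^2,\dots,x_d^2$. By Lemma~\ref{lem:dudley}, the Yatracos class has VC-dimension at most $m+2d+1\le3p$. Now apply Theorem~\ref{thm:vc}(i). \qed

\subsection{Proof of the lower bound in Theorem~\ref{thm:graph}}

Let $f_0$ be the standard normal density or the uniform density on $\{-1,1\}^d$, according to the class. Write $|\cdot|$ for the Euclidean norm. For $|\theta|\le1/(4e)$, let
\[
f_\theta=f_0\,e^{\langle\theta,T\rangle}/Z(\theta),
\]
where $Z(\theta)$ normalizes. These densities belong to $\sF$: in the normal case, the inverse covariance matrix has the required zeros, and it is within Frobenius distance $\sqrt2|\theta|<1$ of the identity. The first estimate below is a version of the $L^1$ bound of~\cite[Section~4.1]{DMR}.

\begin{lem}\label{lem:local}
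If $|\theta|,|\theta'|\le1/(4e)$ and $v\in\R^p$, then
\[
\|f_\theta-f_{\theta'}\|_1\ge\frac{|\theta-\theta'|}9-c\big(|\theta|^2+|\theta'|^2\big),\qquad
\Var_{f_\theta}\langle v,T\rangle\le c|v|^2 .
\]
\end{lem}
\begin{proof}
Write $\|\cdot\|_{(q)}$ for the $L^q$ norm under $f_0$. Under $f_0$, the polynomial $Y_v=\langle v,T\rangle$ has mean $0$ and variance $|v|^2$. It has degree at most two, so hypercontractivity gives $\|Y_v\|_{(q)}\le(q-1)|v|$ for $q\ge2$, in both cases~\cite[Chapters~9 and~11]{ODonnell}. Using $j!\ge(j/e)^j$,
\[
\|e^{Y_\theta}-1-Y_\theta\|_{(2)}\le\sum_{j\ge2}\frac{(2j|\theta|)^j}{j!}\le\sum_{j\ge2}(2e|\theta|)^j\le c|\theta|^2 .
\]
Hence $1\le Z(\theta)\le1+c|\theta|^2$, and so $\|f_\theta/f_0-1-Y_\theta\|_{(2)}\le c_1|\theta|^2$. H\"older's inequality gives $\|Y_v\|_{(1)}\ge\|Y_v\|_{(2)}^3/\|Y_v\|_{(4)}^2\ge|v|/9$. The first claim follows on taking $v=\theta-\theta'$. By the Cauchy--Schwarz inequality, the variance in the second claim is at most $\|Y_v\|_{(4)}^2\|f_\theta/f_0\|_{(2)}\le c_2|v|^2$.
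\end{proof}

For a small constant $c_0\le1/(4e)$ to be chosen, let
\[
\tau=c_0\min\Big\{1,\sqrt{\frac pn}+\frac p{\eps n}\Big\},\qquad\ell=\frac\tau{\sqrt p},\qquad\Theta=[-\ell,\ell]^p .
\]
Let $\hat f$ be a private estimator with worst-case expected error $\alpha$. Let $\hat\theta\in\Theta$ minimize $\TV(\hat f,f_{\hat\theta})$. Then $\hat\theta$ is private, $|\hat\theta|\le\tau$, and $\|f_{\hat\theta}-f_\theta\|_1\le4\TV(\hat f,f_\theta)$ for $\theta\in\Theta$. By Lemma~\ref{lem:local}, the mean $g(\theta)=\E_\theta\hat\theta$ satisfies
\begin{equation}\label{eq:bias}
|g(\theta)-\theta|\le36\alpha+c_1\tau^2\qquad\text{for all }\theta\in\Theta .
\end{equation}

We bound the divergence of $g$ in two ways. Put $V_i=T(X_i)-\E_\theta T(X_i)$. Since $\hat\theta$ is bounded and $\Theta$ lies in the interior of the natural parameter space, we may differentiate under the integral sign to get
\[
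\dv g(\theta)=\sum_{i=1}^n\E_\theta\langle\hat\theta,V_i\rangle .
\]
By Lemma~\ref{lem:local}, this is at most $\tau\E_\theta|\sum_iV_i|\le c\tau\sqrt{np}$.

Next, let $\hat\theta_i$ be the estimate computed after replacing $X_i$ by an independent copy. Condition on both samples. The function $\langle\cdot,V_i\rangle$ is bounded by $\tau|V_i|$ on $\Theta$. Apply the definition of privacy to the level sets of its positive and negative parts, integrate over the level, and then remove the conditioning. This gives
\[
\E_\theta\langle\hat\theta,V_i\rangle\le\E_\theta\langle\hat\theta_i,V_i\rangle+(e^\eps-1)\E_\theta|\langle\hat\theta_i,V_i\rangle|+2\delta\tau\E_\theta|V_i| .
\]
As $\hat\theta_i$ and $V_i$ are independent, the first term is zero. By Lemma~\ref{lem:local}, the other two add up to at most $c\tau(\eps+\delta\sqrt p)$. Summing over $i$ and using $\delta\le1/n$, we conclude that
\[
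\dv g(\theta)\le c_2\tau\min\{\sqrt{np},\ \eps n+p\}\le3c_2c_0\,p\le p/2,
\]
provided that $c_0$ is small enough.

Now let $\omega(\theta)=\prod_{j=1}^p\ell^{-1}\cos^2(\pi\theta_j/(2\ell))$. This is a probability density on $\Theta$ that vanishes on the boundary, and
\[
\int_\Theta|\nabla\omega|\le\Big(\int_\Theta|\nabla\omega|^2/\omega\Big)^{1/2}=\frac{\pi\sqrt p}\ell=\frac{\pi p}\tau .
\]
Integration by parts and \eqref{eq:bias} give
\[
\frac p2\ge\int_\Theta\omega\dv g=p-\int_\Theta\langle g(\theta)-\theta,\nabla\omega(\theta)\rangle\dif\theta\ge p-\frac{\pi p}\tau\big(36\alpha+c_1\tau^2\big).
\]
Thus $36\alpha\ge\tau/(2\pi)-c_1\tau^2$. This is at least $\tau/(4\pi)$ if $c_0\le1/(4\pi c_1)$, which completes the proof. \qed

\section{Discussion}\label{sec:discussion}

We close with four questions.
\begin{enumerate}[label=\textit{\arabic*.}]
\item \textit{The remaining logarithms.} The privacy terms in the two parts of Theorem~\ref{thm:vc} differ by a factor of order $\log L\cdot\log(e+n/(kD))$. The first factor comes from the slope of $\log u$ in Proposition~\ref{prop:private}, and the second from the uniform bounds in Lemmas~\ref{lem:deviation} and~\ref{lem:list}. Can both be removed?

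\item \textit{Weaker forms of robustness.} Theorem~\ref{thm:robust} assumes robustness against an adversary who sees the sample. Is a nearly linear overhead still possible if the estimator only tolerates i.i.d.\ samples from a distribution close to the class?

\item \textit{The approximation factor.} Without privacy, the minimum distance estimate has the factor $3$ in front of $\inf_f\TV(f,P)$. Theorem~\ref{thm:vc}(i) has a larger constant. Can the factor $3$ be attained privately, with a number of samples that depends on the class only through $D$?

\item \textit{Computation.} Lemma~\ref{lem:stable} solves a convex problem in a function space. For which classes can one evaluate its solution, or another stable vote, quickly enough to generate the published points in polynomial time?
\end{enumerate}

\end{document}
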